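\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\A}{\mathcal{A}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Csf}{\mathsf{C}}
\newcommand{\wt}{\widetilde}
\newcommand{\ov}{\overline}
\newcommand{\inv}{^{-1}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ch}{char}

\begin{document}

\title[The Borel--Tits conjecture]{On the Borel--Tits conjecture for abstract homomorphisms of isotropic groups}
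\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 20G15; Secondary 20G35}
\keywords{Abstract homomorphism, isotropic group, restriction of scalars}

\begin{abstract}
We prove the conjecture of Borel and Tits on abstract homomorphisms for all isotropic simply connected simple groups over fields of characteristic zero. There is no restriction on the rank, on the unipotent radical of the target, or on the target field. The proof also works over every infinite field $k$ of characteristic $p$ with $[k:k^p]<\infty$. Without this finiteness condition, we find counterexamples in every positive characteristic. For absolutely almost simple simply connected groups, this determines exactly the pairs of fields for which the conjecture is true.
\end{abstract}

\maketitle

\section{Introduction}\label{S-Intro}

In this paper we decide when the abstract representations of an isotropic simply connected group have the form predicted by Borel and Tits in \cite[8.19]{BT}. The answer, given in Theorems \ref{T-Main} and \ref{T-Sharp}, is that they always do, apart from explicit exceptions over fields of infinite degree of imperfection.

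For a group $G$ over a field $k$, write $G^+$ for the subgroup of $G(k)$ generated by the groups $R_u(P)(k)$, where $P$ runs over the parabolic $k$-subgroups. If $A$ is a finite-dimensional commutative algebra over a field $k'$, a ring homomorphism $f\colon k\to A$ gives an algebraic $k'$-group $R_{A/k'}(G_A)$, by base change and restriction of scalars. It also gives a homomorphism
\[
F\colon G(k)\to G(A)=R_{A/k'}(G_A)(k').
\]
We take the conjecture in the form given in \cite{IR3}.

\vskip3mm
\noindent (BT)\quad \parbox{0.88\textwidth}{Let $G$ and $G'$ be algebraic groups over infinite fields $k$ and $k'$, and let $\rho\colon G(k)\to G'(k')$ be an abstract homomorphism with $\rho(G^+)$ Zariski-dense. Then there are $A$ and $f$ as above and a $k'$-morphism of algebraic groups $\sigma\colon R_{A/k'}(G_A)\to G'$ such that $\rho=\sigma\circ F$ on $G^+$.}
\vskip3mm

\noindent Such a factorization is called a \emph{standard description}. One has to assume that $G$ is simply connected. For instance, the action of $\mathrm{PGL}_2(\mathbb C)$ on $\mathbb C^2\otimes\ov{\mathbb C^2}$ has Zariski closure $\mathrm{SO}_4$, which is not a quotient of any $\mathrm{PGL}_2(A)$.

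Borel and Tits treated reductive $G'$ in \cite{BT}, and Tits sketched the case $k=k'=\mathbb R$ (see \cite{IR3}). In characteristic zero, Lifschitz and A.~Rapinchuk \cite{LR} dealt with split $G$ when $R_u(G')$ is commutative. Building on an idea of Kassabov and Sapir \cite{KS}, I.~Rapinchuk used algebraic rings to prove (BT), for $k'$ algebraically closed of characteristic zero, when $G$ is split of rank $\ge2$ \cite{IR} and when $G=\SL_{n,D}$ with $n\ge3$ \cite{IR1}. For the same $k'$, Rapinchuk and Ruiter \cite{RR} proved it for the quasi-split groups $\SU_{2n}(L,h)$, $n\geq 2$, provided that $R_u(G')$ is commutative. In positive characteristic, split groups over perfect fields were handled by Seitz \cite{Seitz}; see also \cite{BR}. As far as we know, the conjecture has remained open even for $\SL_2$ over general fields of characteristic zero.

Here is our main result. We use the conventions $\Csf_1=\mathsf A_1$ and $\Csf_2=\mathsf B_2$.

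\begin{theorem}\label{T-Main}
Let $k$ be an infinite field of characteristic $p\ge0$, let $k'$ be a field, and let $G$ be a simply connected semisimple $k$-group all of whose $k$-simple factors are $k$-isotropic. Assume one of the following:
\begin{enumerate}
\item[(i)] $p=0$;
\item[(ii)] $p>0$ and $[k:k^p]<\infty$;
\item[(iii)] $\ch k'=p>0$ and $[k':k'^p]<\infty$, and, if $p=2$, the absolute root system of $G$ has no component of type $\Csf_n$, $n\ge1$.
\end{enumerate}
Let $\rho\colon G^+\to\GL_m(k')$ be an abstract representation, and let $H$ be the Zariski closure of its image. Then there are a finite-dimensional commutative $k'$-algebra $A$, a ring homomorphism $f\colon k\to A$ with Zariski-dense image, and a surjective $k'$-morphism of algebraic groups $\sigma\colon R_{A/k'}(G_A)\to H$ such that $\rho=\sigma\circ F$ on $G^+$.

Every extension of $\rho$ to $G(k)$ has the form $g\mapsto\chi(g)\,\sigma(F(g))$, where $\chi$ is a homomorphism from $G(k)/G^+$ to the centralizer of $H$.
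\end{theorem}

If $G$ is quasi-split, then $G(k)=G^+$. So the theorem of \cite{RR} holds with no hypothesis on the unipotent radical. That hypothesis amounts to requiring that the radical of a minimal $A$ have square zero (Corollary \ref{C-Isogeny}). In characteristic zero the theorem also extends to nonreductive perfect groups (Corollary \ref{C-Perfect}). Conditions (i) and (ii) cover all infinite fields that are perfect, local or finitely generated.

The list (i)--(iii) cannot be enlarged.

\begin{theorem}\label{T-Sharp}
Let $G$ be an absolutely almost simple, simply connected, isotropic group over an infinite field $k$, and let $k'$ be a field for which none of {\rm(i)--(iii)} holds. If $k$ embeds in a finite extension of $k'$, then some representation $\rho\colon G^+\to\GL_m(k')$ has no standard description as a homomorphism to the Zariski closure of its image. If there is no such embedding, every representation of $G^+$ over $k'$ is trivial.
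\end{theorem}

For example, (BT) fails for $G=\SL_n$ and $k=k'=\mathbb F_p(t_1,t_2,\dots)$, for every prime $p$ and every $n\geq 2$.

\begin{remark}\label{R-CP}
It is reported in \cite{IR3} and \cite{RR} that Conrad and Prasad obtained counterexamples to (BT) from pseudo-reductive groups when $p=2$ and $[k:k^2]=2$. The examples are not written out there. Theorem \ref{T-Main} shows that such fields give no counterexample with $G$ as in that theorem, provided $A$ and $f$ are unrestricted, as they are in (BT). We do use this freedom: in our construction $f$ may involve extracting $p$-th roots. See Proposition \ref{P-Dense} and Remark \ref{R-Root}.
\end{remark}

The proof has three steps. In \cite{IR}, \cite{IR1} and \cite{RR}, the multiplication in $A$ comes from commutator relations, which requires relative rank at least $2$. We obtain $A$ instead from the action of a torus on the additive functions on the image of a root subgroup. This shows that $\rho$ is given by polynomials in $f$ on two opposite unipotent subgroups. Next, we modify $A$ so that $f(k)$ becomes dense. Finally, we show that the Zariski closure of the image of $(F,\rho)$ is a central extension of $G(A)$, and that this extension is trivial. For the last point we follow Steinberg's treatment of central extensions \cite[\S\S6--7]{Steinberg}. As in the split case \cite{IR}, the Steinberg symbols vanish by a density argument. For nonsplit $G$, the dense sets of relations that this requires are supplied by Gille's theorem on $R$-equivalence \cite{Gille}.

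Section \ref{S-Elementary} contains the facts we need about $G^+$. The algebra $A$ is constructed in \S\ref{S-Algebra}. Theorem \ref{T-Main} is proved in \S\ref{S-Rationality}, and Theorem \ref{T-Sharp} in \S\ref{S-Counter}.

\vskip2mm
\noindent{\sc Notations and conventions:} Rings are commutative and unital; the zero algebra is allowed, and accounts for the trivial representation. Algebraic groups are smooth and affine. We write $k_s$ for a separable closure of $k$ and $K$ for an algebraic closure of $k'$, and we identify $K$-varieties with their sets of $K$-points. We use two standard facts without comment. The Zariski closure of a group of $k'$-points is a $k'$-group. A $K$-morphism of affine $k'$-varieties that takes a dense set of $k'$-points to $k'$-points is defined over $k'$.

\section{Elementary subgroups and root subgroups}\label{S-Elementary}

Let $G$ be a simply connected semisimple group over an infinite field $k$, with all $k$-simple factors isotropic. Fix a maximal $k$-split torus $S$, a maximal $k$-torus $T\supset S$, and a finite Galois extension $L/k$ that splits $T$. Let $\Phi\subset X^*(T)$ be the absolute root system.

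\subsection{Elementary subgroups}
Choose $\lambda\in X_*(S)$ that is orthogonal to no relative root. Let $U_\pm$ be the $k$-subgroup generated by the root groups $U_\beta$ with $\pm\langle\beta,\lambda\rangle>0$, and let $M=Z_G(S)$. Then $MU_\pm$ are opposite minimal parabolic $k$-subgroups, and multiplication identifies $U_-\times M\times U_+$ with an open subvariety $\Omega\subset G$. By \cite[Proposition 6.2]{BT}, the groups $U_\pm(k)$ generate $G^+$. The same is true over any purely transcendental extension of $k$, since $S$ remains a maximal split torus.

Recall that \emph{$R$-equivalence} on $G(k)$ is the equivalence relation generated by the pairs of points that are values, at $k$-points, of one $k$-rational map $\mathbb A^1\dashrightarrow G$.

\begin{theorem}[{Gille \cite[Th\'eor\`eme 7.2]{Gille}}]\label{T-Gille}
The group $G^+$ is the $R$-equivalence class of $1$ in $G(k)$.
\end{theorem}

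Gille states this for absolutely almost simple groups. The general case follows because $G$ is a product of Weil restrictions of such groups; see also \cite[\S2]{Ces}.

\begin{lemma}\label{L-Word}
Let $j\colon E\to G$ be a $k$-homomorphism, where $E$ is a connected $k$-group that is a $k$-rational variety. There are a dense affine open $k$-subvariety $W\subset E$ and $k$-morphisms $u_1,\dots,u_r$, each from $W$ to $U_+$ or to $U_-$, such that $j|_W=u_1\cdots u_r$. In particular, $j(E(k))\subset G^+$.
\end{lemma}

\begin{proof}
Let $\kappa=k(E)$, and let $\eta\in E(\kappa)$ be the generic point. By translation, $1$ has an open neighborhood in $E$ that is $k$-isomorphic to an open subset of an affine space. A line in this space joins $\eta$ to $1$ over $\kappa$. By Theorem \ref{T-Gille} over $\kappa$, the element $j(\eta)$ is a product of elements of $U_\pm(\kappa)$. These are the required maps $u_i$. The last claim holds because $E(k)$ is dense in $E$, so that $E(k)=W(k)W(k)$.
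\end{proof}

Put $D=T(k)\cap G^+$. The lemma applies to $S$ and to the norm map $N\colon R_{L/k}(T_L)\to T$. Hence
\begin{equation}\label{E-D}
S(k)\subset D\qquad\text{and}\qquad N(T(L))\subset D.
\end{equation}

\subsection{Root subgroups}\label{SS-Roots}
Call a root \emph{even} if it lies in $2X^*(T)$. The even roots are the long roots in the components of type $\Csf_n$, $n\ge1$. For any other root $\beta$ there is $\mu\in X_*(T)$ with $\langle\beta,\mu\rangle=1$. We also note that every root is conjugate under the Weyl group to a root $\beta$ with $\langle\beta,\lambda\rangle>0$. Indeed, its orbit spans the same space as its irreducible component, and $\lambda$ is nonzero on each component.

Let $k_\beta\subset L$ be the field of definition of a root $\beta$. List the Galois orbits of roots of $U_+$ so that $\langle\beta,\lambda\rangle$ is nonincreasing. By the commutator relations, the root groups in the first $i$ orbits form a normal $T$-stable $k$-subgroup $U_i$ of $U_+$, and
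\begin{equation}\label{E-Filtration}
U_i/U_{i-1}\simeq R_{k_\beta/k}(\G_a)
\end{equation}
for $\beta$ in the $i$-th orbit. Here $T(k)$ acts on $k_\beta$ through $\beta$. All these groups are $k$-split unipotent. So they are affine spaces as varieties, and the quotient maps between them are surjective on $k$-points. The same applies to $U_-$.

\begin{lemma}\label{L-Field}
Suppose $\langle\beta,\lambda\rangle\ne0$. Put $l=k_\beta$, and let $l_0\subset l$ be the subring generated by $\beta(D)$. Then $\beta(D)\supset k^{\times2}$, and $l_0$ is a field. Under any of the conditions {\rm(i)--(iii)}, we have $[l:l_0]<\infty$.
\end{lemma}

\begin{proof}
By \cite[Th\'eor\`eme 7.2]{BT1}, either $\beta|_S$ or $2\beta|_S$ is a root of a split reductive subgroup with maximal torus $S$. So some cocharacter of $S$ has pairing $2$ with $\beta$, and (\ref{E-D}) gives $\beta(D)\supset k^{\times2}$. Thus $l_0$ contains $k$ if $p\ne2$, and contains $k^2$ if $p=2$. It follows that $l_0$ is a field, and that $[l:l_0]<\infty$ unless $p=2$ and $[k:k^2]=\infty$.

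In the remaining case (iii) holds, so there is $\mu\in X_*(T)$ with $\langle\beta,\mu\rangle=1$. Since $[l^2:k^2]<\infty$, it is enough to prove that $l=l_0l^2$. Otherwise there is a nonzero derivation $\partial$ of $l$ that vanishes on $l_0$. Extend it to $L$. For $\gamma\in\Gal(L/k)$ put $n_\gamma=\langle\beta,\gamma\mu\rangle$. By (\ref{E-D}),
\[
\beta(N(\mu(x)))=\prod_\gamma\gamma(x)^{n_\gamma}\in l_0\qquad(x\in L^\times).
\]
Let $\theta$ be a primitive element of $L/k$, and take $x=\theta+a+b^2$ with $a,b\in k$. Logarithmic differentiation gives
\[
\sum_\gamma n_\gamma\,\frac{\partial(\gamma\theta)+\partial a}{\gamma\theta+a+b^2}=0 .
\]
For fixed $a$, the left side is a rational function of $b^2$ with infinitely many zeros, so all its residues vanish. As $n_1=1$, we get $\partial\theta+\partial a=0$ for every $a\in k$. Hence $\partial$ vanishes on $k$ and on $\theta$, a contradiction.
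\end{proof}

\section{Constructing the algebra $A$}\label{S-Algebra}

By a \emph{pair} $(A,f)$ we mean a finite-dimensional $k'$-algebra $A$ with a ring homomorphism $f\colon k\to A$. We put $\A=A\otimes_{k'}K$, and call the pair \emph{dense} if $f(k)$ is Zariski-dense in $\A$. For a smooth, geometrically connected, affine $k$-variety $X$, the set $X(\A)=R_{A/k'}(X_A)(K)$ is a smooth irreducible affine $K$-variety. This construction preserves products, open immersions and closed immersions \cite[\S A.5]{CGP}. We write $F\colon X(k)\to X(\A)$ for the map induced by $f$.

If $A\ne0$ and $W\subset X$ is open, then $F(x)\in W(\A)$ if and only if $x\in W(k)$. Comparing $X$ with an affine space, we see that
\begin{equation}\label{E-Dense}
\text{$F(X(k))$ is dense in $X(\A)$ if the pair is dense and $X$ is $k$-rational.}
\end{equation}

\begin{definition}
A function $X(k)\to K$ is \emph{$A$-regular} if it is the composite of $F$ with a regular function on $X(\A)$. A map from $X(k)$ to an affine $K$-variety $Y$ is $A$-regular if its composite with every regular function on $Y$ is.
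\end{definition}

An $A$-regular map is $(A\times A')$-regular for any pair $(A',f')$, and stays $A$-regular when composed with a $k$-morphism $X'\to X$. If $F(X(k))$ is dense, an $A$-regular map is the composite of $F$ with a unique morphism $X(\A)\to Y$.

\subsection{Unipotent subgroups}
The following lemma is the source of the algebra.

\begin{lemma}\label{L-Affine}
Let $l/k$ be a finite extension. Let an abelian group $D$ act on $l$ through a homomorphism $\beta\colon D\to l^\times$ with infinite image. Suppose that the ring $l_0$ generated by $\beta(D)$ is a field with $[l:l_0]<\infty$. Then every representation $\rho\colon D\ltimes l\to\GL_m(k')$ is $A$-regular on $l=R_{l/k}(\G_a)(k)$ for some pair $(A,f)$.
\end{lemma}

\begin{proof}
Let $V$ be the closure of $\rho(l)$ in $\GL_m(K)$. The preimage of $V^\circ$ in $l$ is a subspace of finite index over the infinite field $l_0$. So $V$ is connected and commutative, and $V/V_u$ is a torus. By rigidity of tori, $\ov{\rho(D)}{}^\circ$ acts trivially on $V/V_u$. Choose $t\in D$ with $\rho(t)\in\ov{\rho(D)}{}^\circ$ and $\beta(t)\ne1$. Then
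\[
\rho\big((\beta(t)-1)x\big)=[\rho(t),\rho(x)]\in V_u\qquad(x\in l),
\]
so $V$ is unipotent. If $\ch K=p'>0$, then $V$ is killed by $p'$. This is clear if $\ch l=p'$; otherwise $l$ is $p'$-divisible and $V=1$. In every case, then, $V\simeq\G_a^d$ by \cite[Theorem 3.4.7]{Springer}.

The action of $\ov{\rho(D)}$ on $K[V]$ is locally finite and preserves additive functions. Hence $K[V]$ is generated by a finite-dimensional $D$-stable space $P_0$ of additive functions. We regard its elements as functions on $l$, and let $l$ act on additive functions by $(a\cdot\varphi)(x)=\varphi(ax)$. Then $P_0$ is stable under $l_0$. As $[l:l_0]<\infty$, it generates a finite-dimensional $l$-stable $K$-space $P_1$.

Each element of $P_0$ is a polynomial in the entries of $\rho$, and these entries lie in $k'$. So $P_1$ has a basis of functions with values in one finite extension $k''$ of $k'$. The set $P$ of all $k''$-valued functions in $P_1$ is an $l$-stable $k''$-form of $P_1$. In particular, $\dim_{k'}P<\infty$.

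Let $f\colon k\to\End_{k'}(P)$ be the action of $k$, and let $A$ be the $k'$-span of $f(k)$. If $\{e_i\}$ is a basis of $l/k$ and $\varphi\in P$, then
\[
\varphi\Big(\sum a_ie_i\Big)=\sum\big(f(a_i)\varphi\big)(e_i)\qquad(a_i\in k).
\]
The right side is a $k'$-linear function of the $f(a_i)$, so $\varphi$ is $A$-regular. Since $P$ spans $P_1\supset P_0$ over $K$, the lemma follows.
\end{proof}

\begin{proposition}\label{P-Unipotent}
Assume one of {\rm(i)--(iii)}. For every representation $\rho\colon G^+\to\GL_m(k')$ there is a pair $(A,f)$ such that $\rho$ is $A$-regular on $U_+(k)$ and on $U_-(k)$.
\end{proposition}

\begin{proof}
By symmetry we need only treat $U_+$. We prove, by induction on $\dim V$, the following statement for the groups $V=U_+/U_i$: every representation $\rho$ of $D\ltimes V(k)$ over $k'$ is $A$-regular on $V(k)$ for some pair.

Let $V\neq 1$, and put $V_1=U_{i+1}/U_i$. By (\ref{E-Filtration}) and Lemmas \ref{L-Field} and \ref{L-Affine}, $\rho$ is $A$-regular on $V_1(k)$ for some $(A,f)$. Consider
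\[
\rho'=(F,\rho)\colon D\ltimes V(k)\to(T\ltimes V)(A)\times\GL_m(k').
\]
Let $\Delta\supset\Delta_V\supset\Delta_1$ be the closures of the images of $D\ltimes V(k)$, $V(k)$ and $V_1(k)$. They are $k'$-groups, and $\Delta_1$ is normal in $\Delta$.

Every regular function on $\GL_m$ agrees on $\rho'(V_1(k))$, and therefore on $\Delta_1$, with a regular function on $V_1(\A)$. Thus the projection $\Delta_1\to V_1(\A)$ is a closed immersion. It follows that
\[
\Delta_V\to V(\A)\times\Delta/\Delta_1
\]
has trivial scheme-theoretic kernel, and so is a closed immersion too.

Now $\rho'$ induces a homomorphism $D\ltimes(V/V_1)(k)\to(\Delta/\Delta_1)(k')$. Since $\Delta/\Delta_1$ is a linear $k'$-group, this map is $A'$-regular on $(V/V_1)(k)$ for some $(A',f')$, by induction. Therefore $\rho'\colon V(k)\to\Delta_V$ is $(A\times A')$-regular, and so is $\rho|_{V(k)}$.
\end{proof}

\begin{remark}\label{R-Trivial}
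The construction of $P_0$ only uses that $\beta(D)$ is infinite and $l_0$ is a field. If $\rho(l)\ne1$, then $l_0$ acts on the $k''$-valued functions in $P_0$, which form a nonzero finite-dimensional $k'$-space. So $l_0$ embeds in a finite extension of $k'$. In Lemma \ref{L-Field}, the field $l_0$ always contains $k$ or $k^2\simeq k$. Working up the filtration (\ref{E-Filtration}), we obtain the following, without assuming (i)--(iii): if $k$ embeds in no finite extension of $k'$, then every representation of $G^+$ over $k'$ kills $U_\pm(k)$, and hence is trivial.
\end{remark}

\subsection{Making the image dense}
Replacing $A$ by the $k'$-span of $f(k)$ does not change the class of $A$-regular functions. So suppose that $f(k)$ spans $A$. Let $\Sigma(A)$ be the finite set of embeddings $k\to K$ obtained by composing $f$ with the $k'$-algebra homomorphisms $A\to K$. Then
\begin{equation}\label{E-Local}
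\A=\prod_{\tau\in\Sigma(A)}\A_\tau,
\end{equation}
where $\A_\tau$ is a local $K$-algebra and the component $f_\tau\colon k\to\A_\tau$ reduces to $\tau$. When $p>0$, we write $\tau^q$ for the embedding $a\mapsto\tau(a)^q$, where $q\in p^{\mathbb Z}$. These embeddings are pairwise distinct, because $k$ is infinite.

\begin{lemma}\label{L-Dense}
Suppose that $f(k)$ spans $A$. If $p>0$, suppose also that $\tau^q\notin\Sigma(A)$ for all $\tau\in\Sigma(A)$ and all $q\ne1$. Then $(A,f)$ is dense.
\end{lemma}

\begin{proof}
We may assume $A\neq0$, so that $\ch K=p$. The closure of $f(k)$ is a subring of $\A$ that spans $\A$. It suffices to show that it contains the scalars $K$. If $p=0$, this holds because $\mathbb Z$ is dense in $K$.

Let $p>0$. For a large power $Q$ of $p$, we have $f(a^Q)=(\tau(a)^Q)_\tau\in K^{\Sigma(A)}$ for all $a\in k$. If the subgroup formed by these elements were not dense in $K^{\Sigma(A)}$, a nonzero additive polynomial would vanish on it. That would be a linear relation among the pairwise distinct characters $\tau^{Qp^j}$ of $k^\times$, which is impossible.
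\end{proof}

\begin{proposition}\label{P-Dense}
Assume one of {\rm(i)--(iii)}. For every pair $(A,f)$ there is a dense pair $(B,g)$ such that all $A$-regular functions are $B$-regular.
\end{proposition}

\begin{proof}
We may assume that $A\ne0$ is spanned by $f(k)$ and, by Lemma \ref{L-Dense}, that $p>0$. Let $\Sigma_0$ consist of the elements of $\Sigma(A)$ that are not of the form $\tau^q$ with $\tau\in\Sigma(A)$ and $q>1$. It is stable under $\Aut(K/k')$. For each $\tau\in\Sigma(A)$ there is a unique $q=q(\tau)\ge1$ with $\tau^{1/q}\in\Sigma_0$.

Let $\A'_\tau$ be the ring $\A_\tau$ with a new $K$-algebra structure, in which $c\in K$ acts as $c^q$. The $K$-algebra homomorphism $\A'_\tau\to K$ takes $f_\tau(a)$ to $\tau(a)^{1/q}$. The identity map $\A'_\tau\to\A_\tau$ is polynomial: in a common basis, it raises the coordinates to the $q$-th power. Let $B$ be the $k'$-subalgebra of $\A'=\prod\A'_\tau$ generated by $f(k)$, and let $g\colon k\to B$ be the map given by $f$.

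We claim that $\dim_{k'}B<\infty$. It is enough to show that each subring $k'^q[f_\tau(k)]$ of $\A_\tau$ has finite dimension over $k'^q$. If $[k':k'^p]<\infty$, this is so because the subring lies in the image of $A$. If $[k:k^p]<\infty$, take $Q\ge q$ as in the previous proof. Then the subring is a finite module over
\[
k'^q[f_\tau(k^Q)]=k'^q[\tau(k)^Q]\subset\big(k'[\tau(k)]\big)^q .
\]
The last field is finite over $k'^q$, since $k'[\tau(k)]$ is a quotient of $A$. This proves the claim.

The kernels of the maps $B\to\A'_\tau\to K$ have nilpotent intersection, so they include every maximal ideal of $B$. Hence every $k'$-algebra homomorphism $B\to K$ is conjugate to one of these maps under $\Aut(K/k')$. Thus $\Sigma(B)=\Sigma_0$, and $(B,g)$ is dense by Lemma \ref{L-Dense}. Finally, $B\otimes_{k'}K\to\A'\to\A$ is a ring homomorphism, is polynomial, and takes $g(a)$ to $f(a)$. So $A$-regular functions are $B$-regular.
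\end{proof}

\section{Rationality and the proof of Theorem \ref{T-Main}}\label{S-Rationality}

Let $\rho$ be as in Theorem \ref{T-Main}; we may assume it is nontrivial. By Propositions \ref{P-Unipotent} and \ref{P-Dense}, there is a dense pair $(A,f)$, with $A\ne0$, such that $\rho$ is $A$-regular on $U_\pm(k)$. By (\ref{E-Dense}), there are morphisms $\psi_\pm\colon U_\pm(\A)\to H$ with $\psi_\pm\circ F=\rho$ on $U_\pm(k)$. They are homomorphisms by density. Put
\[
s=(F,\rho)\colon G^+\to G(\A)\times H,\qquad \wt G=\ov{s(G^+)},
\]
and let $\pi\colon\wt G\to G(\A)$ be the projection. We will prove that $\pi$ is an isomorphism.

The closure $\wt U_\pm$ of $s(U_\pm(k))$ is the graph of $\psi_\pm$, so $\pi$ maps it isomorphically onto $U_\pm(\A)$. The groups $\wt U_\pm$ generate a closed connected subgroup \cite[Proposition 2.2]{Borel}, which contains $s(G^+)$ and is therefore $\wt G$.

By (\ref{E-Local}) and Hensel's lemma, $f$ extends to a ring homomorphism $k_s\to\A$, which we fix. Then $G(\A)$ is a Chevalley group over $\A$. It has the usual root elements $x_\beta(a)$, for $\beta\in\Phi$ and $a\in\A$. For $a\in\A^\times$ we put
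\begin{equation}\label{E-wh}
w_\beta(a)=x_\beta(a)\,x_{-\beta}(-a\inv)\,x_\beta(a),\qquad h_\beta(a)=w_\beta(a)\,w_\beta(1)\inv ,
\end{equation}
so that $h_\beta(a)=\beta^\vee(a)$. Fix a system of positive roots, and let $N_\pm\subset G(\A)$ be generated by the $x_\beta(\A)$ with $\pm\beta>0$. Multiplication identifies $N_-\times T(\A)\times N_+$ with an open subset $\Omega_0$ of $G(\A)$. Since $G$ is simply connected, $T(\A)$ is the direct product of the groups $h_\alpha(\A^\times)\simeq\A^\times$, for $\alpha$ simple.

The groups $U_\pm(\A)$ generate $G(\A)$. Indeed, the subgroup they generate is normalized by the open set $\Omega(\A)$, so it is normal. By the remark on Weyl group orbits in \S\ref{SS-Roots}, it contains every $x_\beta(\A)$, and hence it contains $\Omega_0$. In particular, $\pi$ is surjective and $F(G^+)$ is dense in $G(\A)$.

\begin{lemma}\label{L-Central}
The group $C=\ker\pi$ is central in $\wt G$.
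\end{lemma}

\begin{proof}
Let $\wt M=\pi\inv(M(\A))$. Each element of the open set $\pi\inv(\Omega(\A))$ is uniquely a product $u_-yu_+$ with $u_\pm\in\wt U_\pm$ and $y\in\wt M$. The map $u_-yu_+\mapsto y$ is a morphism onto $\wt M$. It takes the dense subset $s(G^+\cap\Omega(k))$ into $s(G^+\cap M(k))$. So the latter group is dense in $\wt M$, and it follows that $\wt M$ normalizes $\wt U_\pm$. As $C\subset\wt M$, we get $[C,\wt U_\pm]\subset C\cap\wt U_\pm=1$.
\end{proof}

Consequently $G(\A)$ acts on $\wt G$ through conjugation by lifts. We write ${}^gy$ for this action.

\begin{lemma}\label{L-Lifts}
For each $\beta\in\Phi$ there is a unique homomorphism $\wt x_\beta\colon\A\to\wt G$ that lifts $x_\beta$ and satisfies ${}^t\wt x_\beta(a)=\wt x_\beta(\beta(t)a)$ for all $t\in T(\A)$. It is a morphism. Moreover:
\begin{enumerate}
\item if $n\in N_G(T)(k_s)$ satisfies $nx_\beta(a)n\inv=x_\gamma(ca)$ for all $a$, then ${}^n\wt x_\beta(a)=\wt x_\gamma(ca)$;
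\item $\pi$ maps the group $\wt N_\pm$ generated by the $\wt x_\beta(\A)$, $\pm\beta>0$, isomorphically onto $N_\pm$.
\end{enumerate}
\end{lemma}

\begin{proof}
Two such lifts differ by a homomorphism $e\colon\A\to C$ with $e(z^2a)=e(a)$ for all $z\in K^\times$. Any such $e$ is trivial, which gives uniqueness. If $\langle\beta,\lambda\rangle\ne0$, the lift of $x_\beta$ to $\wt U_\pm$ is a morphism, and it is equivariant because $\wt M$ normalizes $\wt U_\pm$. For the other roots, conjugate these lifts by elements of $N_G(T)(k_s)$. Statement (1) follows from uniqueness.

For (2), suppose that $y=\prod\wt x_{\beta_i}(a_i)$ lies in $C$, with all $\beta_i$ of the same sign. Choose $\mu\in X_*(T)$ with all $n_i=\langle\beta_i,\mu\rangle$ positive. Then $y={}^{\mu(z)}y=\prod\wt x_{\beta_i}(z^{n_i}a_i)$ for all $z\in K^\times$. The right side is a morphism in $z\in K$, and $z=0$ gives $y=1$. So $\wt N_\pm\to N_\pm$ is bijective. Its inverse is the morphism $\prod x_\beta(a_\beta)\mapsto\prod\wt x_\beta(a_\beta)$.
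\end{proof}

Define $\wt w_\beta(a)$ and $\wt h_\beta(a)$ by (\ref{E-wh}), with $\wt x$ in place of $x$. The next statement says that the Steinberg symbols vanish in $\wt G$.

\begin{proposition}\label{P-Symbols}
The group $\pi\inv(T(\A))$ is commutative, and $\wt h_\beta(ab)=\wt h_\beta(a)\wt h_\beta(b)$ for all $\beta\in\Phi$ and $a,b\in\A^\times$.
\end{proposition}

\begin{proof}
The norm map $R_{L/k}(T_L)\to T$ has a section over $k_s$, so it is surjective on $\A$-points. By (\ref{E-D}) and (\ref{E-Dense}), $F(D)$ is dense in $T(\A)$. Hence the commutative group $\ov{s(D)}$ maps onto $T(\A)$. As $C$ is central, the first claim follows.

For $t\in T(\A)$ we have ${}^t\wt w_\beta(a)=\wt w_\beta(\beta(t)a)$. Together with the first claim, this gives
\[
\wt h_\beta(a)={}^t\wt h_\beta(a)=\wt h_\beta(\beta(t)a)\,\wt h_\beta(\beta(t))\inv .
\]
If $\beta$ is not even, then $\beta(T(\A))=\A^\times$ and the second claim follows.

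To treat the even roots, let $E\subset G$ be the $k$-subgroup generated by their root groups. Over $k_s$ it is a direct product of copies of $\SL_2$. So $E$ is a product of Weil restrictions, along separable extensions, of norm one groups of quaternion algebras. These norm one groups are quadrics with a smooth rational point, and therefore $E$ is $k$-rational.

Apply Lemma \ref{L-Word} to $E$, and lift each factor $u_i$ to $\wt U_\pm$. This gives a morphism $\theta\colon W(\A)\to\wt G$ with $\theta\circ F=s$ on $W(k)$. Let $\wt E=\ov{s(E(k))}$. By (\ref{E-Dense}), $\pi(\wt E)=E(\A)$. On the open set $\wt E\cap\pi\inv(W(\A))$ we have $\theta\circ\pi=\mathrm{id}$, because this holds on the dense subset $s(W(k))$. Hence $\pi\colon\wt E\to E(\A)$ is bijective.

Let $\beta$ be even, and take $z\in K^\times$ with $z^2\ne1$. Then $\wt x_\beta(a)$ is the commutator of any lifts of $h_\beta(z)$ and $x_\beta(a/(z^2-1))$. Choosing the lifts in $\wt E$ shows that $\wt x_\beta(a)\in\wt E$. The same holds for $-\beta$, so $\wt h_\beta$ takes values in $\wt E$. It is therefore multiplicative, as $h_\beta$ is.
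\end{proof}

\begin{proposition}\label{P-Iso}
The map $\pi\colon\wt G\to G(\A)$ is an isomorphism of algebraic groups.
\end{proposition}

\begin{proof}
By Proposition \ref{P-Symbols}, the product $\wt T$ of the groups $\wt h_\alpha(\A^\times)$, for $\alpha$ simple, is a subgroup that $\pi$ maps isomorphically onto $T(\A)$. With Lemma \ref{L-Lifts}(2), we obtain a morphism $\omega\colon\Omega_0\to\wt G$ that is a section of $\pi$ and has image $Y=\wt N_-\wt T\wt N_+$. We claim that $Y$ is dense in $\wt G$.

Clearly $\wt N_-\ov Y=\ov Y$. Let $\alpha$ be a simple root. Consider the elements $v\,\wt x_{-\alpha}(a)\,b$, where $a\in\A^\times$, $b\in\wt T\wt N_+$, and $v$ is a product of elements $\wt x_{-\beta}(\cdot)$ with $\beta>0$, $\beta\ne\alpha$. They are dense in $Y$. By Lemma \ref{L-Lifts}(1), $\wt w_\alpha(1)$ conjugates $v$ into $\wt N_-$, and conjugates $\wt x_\alpha(c)$ to $\wt x_{-\alpha}(-c)$. By definition, $\wt x_{-\alpha}(a)=\wt x_\alpha(a\inv)\,\wt w_\alpha(a\inv)\inv\,\wt x_\alpha(a\inv)$. Hence
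\[
\wt w_\alpha(1)\,\wt x_{-\alpha}(a)=\wt x_{-\alpha}(-a\inv)\,\wt h_\alpha(a\inv)\inv\,\wt x_\alpha(a\inv).
\]
It follows that $\wt w_\alpha(1)\ov Y\subset\ov Y$, with equality because $\ov Y$ is irreducible. The group generated by $\wt N_-$ and the $\wt w_\alpha(1)$ contains every $\wt x_\beta(\A)$. So it contains $\wt U_\pm$ and equals $\wt G$. This proves the claim.

Now $\omega\circ\pi$ is the identity on $Y$, and hence on $\pi\inv(\Omega_0)$. Thus $\pi$ is an isomorphism over $\Omega_0$, and by translation it is an isomorphism everywhere.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T-Main}]
Let $\sigma\colon G(\A)\to H$ be the composite of $\pi\inv$ with the second projection. Then $\sigma\circ F=\rho$ on $G^+$, so $\sigma$ is surjective. It takes the dense set of $k'$-points $F(G^+)$ to $k'$-points, so it is defined over $k'$.

Suppose that $\rho$ is extended to $G(k)$, and let $g\in G(k)$. Since $G^+$ is normal in $G(k)$, the elements $\rho(g)$ and $\sigma(F(g))$ act in the same way on $\rho(G^+)$ by conjugation. So $\chi(g)=\rho(g)\sigma(F(g))\inv$ centralizes $H$. As $\sigma\circ F$ takes values in $H$, the map $\chi$ is a homomorphism, and it is trivial on $G^+$.
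\end{proof}

We close this section with two consequences in characteristic zero.

\begin{corollary}\label{C-Isogeny}
Suppose that $p=0$ and $G$ is absolutely almost simple. If $A$ is chosen of least dimension in Theorem \ref{T-Main}, then $\sigma$ is a central isogeny. In that case $R_u(H)$ is commutative if and only if the radical $J$ of $A$ satisfies $J^2=0$.
\end{corollary}

\begin{proof}
Let $\mathfrak g=\mathrm{Lie}(G)$. The Lie algebra of $R_{A/k'}(G_A)$ is $\mathfrak g\otimes_kA$. Since $\mathrm{ad}\,\mathfrak g$ generates the associative algebra $\End_k(\mathfrak g)$, the ideal $\ker d\sigma$ equals $\mathfrak g\otimes I$ for an ideal $I\subset A$. The kernel of the surjection $G(\A)\to G(\A/I\A)$ is connected, and its Lie algebra is spanned by $\mathfrak g\otimes I$. So $\sigma$ kills this kernel, and $I=0$ by minimality. Thus $\sigma$ is an isogeny, and $R_u(H)$ has Lie algebra $\mathfrak g\otimes J$, whose derived algebra is $\mathfrak g\otimes J^2$.
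\end{proof}

\begin{corollary}\label{C-Perfect}
Suppose that $p=0$. Let $G_1=G\ltimes V$ be a perfect $k$-group, with $G$ as in Theorem \ref{T-Main} and $V$ unipotent. Then every representation $\rho$ of $G_1^+=G^+\ltimes V(k)$ over $k'$ has a standard description.
\end{corollary}

\begin{proof}
Let $\mathfrak v=\mathrm{Lie}(V)$. If $X\in\mathfrak v$ has nonzero weight under $S$, then $a\mapsto\rho(\exp aX)$ is $A$-regular for some pair, by Lemma \ref{L-Affine} with $D=S(k)$ and $l=l_0=k$. The same then holds for the $G^+$-conjugates of $X$. These vectors span $\mathfrak v/[\mathfrak v,\mathfrak v]$. Indeed, the quotient by their span is a $G$-module on which $S$, and hence $G$, acts trivially, and $G_1$ is perfect.

So we can choose finitely many iterated commutators
\[
y_j(a)=[\exp X_1,[\,\dots,[\exp X_{r-1},\exp aX_r]\dots]]\qquad(r\geq1)
\]
of such vectors that give bases of the successive quotients of the lower central series of $V$. Then $(a_j)\mapsto\prod y_j(a_j)$ is an isomorphism from an affine space onto $V$. Hence $\rho$ is $A$-regular on $V(k)$ for some pair.

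Take the product of this pair with one given by Theorem \ref{T-Main} for $\rho|_{G^+}$, and pass to the span of $f(k)$. The result is dense by Lemma \ref{L-Dense}. We obtain $k'$-homomorphisms from $G(\A)$ and from $V(\A)$ to the closure of the image of $\rho$. By density of $F(G^+)$ and $F(V(k))$, they define a homomorphism on $G(\A)\ltimes V(\A)$.
\end{proof}

\section{Counterexamples and the proof of Theorem \ref{T-Sharp}}\label{S-Counter}

The last assertion of Theorem \ref{T-Sharp} is Remark \ref{R-Trivial}. So let $G$ be absolutely almost simple, and suppose that $k\subset k''\subset K$ with $[k'':k']<\infty$. Write $\iota\colon k\to K$ for the inclusion. Since (i)--(iii) fail, we have $p>0$ and $[k:k^p]=\infty$, and one of the next two propositions applies.

The first example twists the derivation homomorphism of \cite[8.18]{BT} by the Frobenius map; compare the algebraic rings studied in \cite{BR}.

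\begin{proposition}\label{P-Counter1}
If $[k':k'^p]=\infty$, then some representation of $G^+$ over $k'$ has no standard description.
\end{proposition}

\begin{proof}
Choose $c_1,c_2,\ldots\in k'$ linearly independent over $k'^p$, and distinct members $t_1,t_2,\dots$ of a $p$-basis of $k$. There is a derivation $\delta\colon k\to(k'')^{1/p}$ with $\delta(t_i)=c_i^{1/p}$. The set $\delta(k)$ lies in no finite extension of $k'$. Nevertheless,
\[
a\mapsto\big(a,\ a^p+\delta(a)^p\varepsilon\big)
\]
is a ring homomorphism from $k$ to the finite-dimensional $k'$-algebra $B=k''\times k''[\varepsilon]$, where $\varepsilon^2=0$. Let $\rho\colon G^+\to R_{B/k'}(G_B)(k')$ be the induced map, and let $H$ be the closure of its image.

The two factors of $B$ give $K$-morphisms $p_1\colon H\to G(K)$ and $p_2\colon H\to G(K[\varepsilon])$. Fix a matrix realization of $G$ over $k$. For $h\in\rho(G^+)$, and hence for all $h\in H$, the reduction of $p_2(h)$ modulo $\varepsilon$ is the entrywise $p$-th power of $p_1(h)$. Therefore $p_2(\ker p_1)$ is commutative.

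Suppose that $\rho=\sigma\circ F$ for a pair $(A,f)$ and a morphism of algebraic groups $\sigma\colon G(\A)\to H$. We may assume that $f(k)$ spans $A$, and use (\ref{E-Local}). The groups $p_1\sigma(G(\A_\tau))$ are connected and commute with each other. They generate $G(K)$, because $G^+$ is dense in $G$. So exactly one of them is nontrivial; let $\tau$ be its index. The other groups $G(\A_{\tau'})$ are perfect, so $p_2\sigma$ kills them as well. Thus $p_1\sigma$ and $p_2\sigma$ factor through $G(\A_\tau)$.

Choose a closed $k$-embedding $x\colon\G_a\to U_+$ and a function $\phi\in k[G]$ with $\phi(x(a))=a$. Applying $\phi$ to $p_i\rho(x(a))$, we find polynomial functions $P_1,P_2$ on $\A_\tau$ such that
\[
\iota=P_1\circ f_\tau,\qquad \delta^p=P_2\circ f_\tau .
\]
Here and below, powers of functions are taken pointwise. By Lemma \ref{L-Dense} over $K$, the set $f_\tau(k)$ is dense in $\A_\tau$. So the $P_i$ are additive, that is, $P_i=\sum_{j\ge0}\mu_{ij}^{p^j}$ with linear forms $\mu_{ij}$.

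Let $k$ act on additive functions $k\to K$ as in Lemma \ref{L-Affine}. Then $(\mu_{ij}\circ f_\tau)^{p^j}$ lies in the generalized eigenspace with character $\tau^{p^j}$. The functions $\iota$ and $\delta^p$ lie in those with characters $\iota$ and $\iota^p$. Generalized eigenspaces for distinct characters are independent. So the first equation gives $\iota=\tau^{p^e}$ for some $e\ge0$, and the second then gives
\[
\delta=(\mu_{2,e+1}\circ f_\tau)^{p^e}.
\]
Since $f(k)\subset A$ and $\dim_{k'}A<\infty$, the right side takes values in a finite extension of $k'$. This is a contradiction.
\end{proof}

The second example comes from the classical action of the symplectic group on quadratic forms in characteristic $2$. It applies even when $k'$ is algebraically closed.

\begin{proposition}\label{P-Counter2}
If $p=2$ and $G$ has type $\Csf_n$, $n\ge1$, then some representation of $G^+$ over $k'$ has no standard description.
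\end{proposition}

\begin{proof}
Enlarging $k''$, we may assume that it contains the splitting field $L$ of $T$. Identify $G_L$ with the symplectic group of the polar form of $Q(v)=\sum_{i=1}^nv_iv_{-i}$, so that $T$ is diagonal. Write $y^{(2)}$ for the entrywise square of a matrix $y$. For $g\in\Sp_{2n}(L)$ the quadratic form $Q\circ g-Q$ has zero polar form. So $Q(gv)-Q(v)=c(g)v^{(2)}$ for a row vector $c(g)$, and
\[
c(gh)=c(g)h^{(2)}+c(h).
\]
Let $\xi\colon L\to L$ be any $L^2$-linear map, applied entrywise to vectors. Since $h^{(2)}$ has entries in $L^2$, the formula
\[
\rho(g)=\begin{pmatrix}g^{(2)}&0\\ \xi(c(g))&1\end{pmatrix}
\]
defines a representation of $\Sp_{2n}(L)$ over $k''$. We restrict it to $G^+$ and regard it as a representation over $k'$.

Take a long root $\beta$ with $\langle\beta,\lambda\rangle>0$. The root groups of its Galois conjugates commute, and form a subgroup $R_{k_\beta/k}(\G_a)$ of $U_+$. After relabelling the coordinates, the subgroup $k\subset k_\beta$ consists of the transformations
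\[
x(a)\colon\quad v_i\mapsto v_i+u_iav_{-i},\quad v_{-i}\mapsto v_{-i}\qquad(1\le i\le n),
\]
where $u_i\in L$ and $u_1\ne0$. Then $Q(x(a)v)-Q(v)=\sum u_iav_{-i}^2$. So $\varphi(a)=\xi(u_1a)$ is an entry of $\rho(x(a))$.

If $\rho$ has a standard description, then $\varphi=P\circ f$ for a polynomial function $P$ on $\A$. The functions $a\mapsto\varphi(ba)$, for $b\in k$, are then polynomials in $f(a)$ of degree at most $\deg P$. So they span a finite-dimensional $K$-space.

Now let $b_1,t_1,b_2,t_2,\dots$ be distinct members of a $2$-basis of $k$. Since $L/k$ is separable, the elements $u_1b_it_j$ are linearly independent over $L^2$. Choose $\xi$ so that $\xi(u_1b_it_j)$ is $1$ for $i=j$ and $0$ otherwise. Then the functions $a\mapsto\varphi(b_ia)$ are linearly independent, and $\rho$ has no standard description.
\end{proof}

This completes the proof of Theorem \ref{T-Sharp}.

\begin{remark}\label{R-Root}
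The same cocycle illustrates the role of roots mentioned in Remark \ref{R-CP}. Let $k=k'$ have characteristic $2$, with $[k:k^2]=2$, and let $\xi\colon k\to k^2$ be $k^2$-linear. Taking entrywise square roots of $\rho$ gives a representation of $\Sp_{2n}(k)$ on $k^{2n+1}$ with diagonal blocks $g$ and $1$. It has the standard description
\[
A=k^{1/2},\qquad f(a)=\sqrt a,\qquad \sigma(h)=\begin{pmatrix}h^{(2)}&0\\ \xi'(c(h))&1\end{pmatrix},
\]
where $\xi'\colon A\to k$ is the $k$-linear form $y\mapsto\sqrt{\xi(y^2)}$.
\end{remark}

\end{document}
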